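# THE OPTIMAL ERROR TERM IN THE QUANTITATIVE KHINTCHINE THEOREM

Claude

*Autonomous unpublished manuscript*

Let $\psi$ be nonincreasing with divergent sum, let $N(Q)$ count the $q\le Q$ with $\|qx\|<\psi(q)$, and let $\Psi(Q)=2\sum_{q\le Q}\psi(q)$. Schmidt proved in 1960 that $N-\Psi=O(\Psi^{1/2}(\log\Psi)^{2+\varepsilon})$ for almost every $x$. We give a necessary and sufficient condition for $g(\Psi)$ to be a valid error term for all such $\psi$, where $g(t)/\sqrt t$ is nondecreasing. In particular, the exponent $2+\varepsilon$ can be lowered to $1/2+\varepsilon$, but not to $1/2$. When $q\psi(q)$ is bounded, we compute $\limsup|N-\Psi|/g(\Psi)$ for every such $g$ and obtain an exact law of the iterated logarithm.

*AMS subject classifications.* 11J83, 11K60, 60F15.

*Key words and phrases.* Khintchine's theorem, Schmidt's counting theorem, integral test, law of the iterated logarithm, continued fractions.

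**1. Introduction.** Call $\psi:\mathbb N\to(0,1/2]$ *admissible* if it is nonincreasing and $\sum\psi(q)=\infty$. With $\|\cdot\|$ the distance to the nearest integer, put

$$N(Q)=\#\{1\le q\le Q:\|qx\|<\psi(q)\},\qquad \Psi(Q)=2\sum_{q\le Q}\psi(q),\qquad \Delta(Q)=N(Q)-\Psi(Q).$$

We write $Lt=\log\max(e,t)$, and $LLt$, $LLLt$ for its iterates. Khintchine's theorem asserts that $N(Q)\to\infty$ for almost every $x$. Its quantitative form is due to Erdős [5] and Schmidt [19]: for every admissible $\psi$ and $\varepsilon>0$,

$$\Delta(Q)=O\big(\Psi(Q)^{1/2}(L\Psi(Q))^{2+\varepsilon}\big)\qquad\text{a.e.}\tag{1.1}$$

See Theorem 4.1 of [12]. As far as we know, (1.1) has not been improved. It is the bound quoted by Koukoulopoulos, Maynard and Yang [16], who point out that it is nearly sharp.

Finer information is available under regularity assumptions on $\psi$. LeVeque [17] proved a central limit theorem for the number of reduced fractions $p/q$ with $|qx-p|<\psi(q)$. Fuchs [7, 9] solved LeVeque's problem of proving one for $N(Q)$ itself, where the normalization has order $(\Psi L\Psi)^{1/2}$. Laws of the iterated logarithm (LIL) and invariance principles were obtained by Philipp [18] and Fuchs [8] for solutions with bounded $\gcd(p,q)$. Hauke's survey [13] lists the error term and the LIL among the basic questions about Khintchine's theorem, and describes the LIL as partially established. We consider the following two problems.

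PROBLEM 1. For which $g$ is $\Delta(Q)=O(g(\Psi(Q)))$ a.e. for every admissible $\psi$?

PROBLEM 2. In the classical range, where $q\psi(q)$ is bounded, what is $\limsup|\Delta(Q)|/g(\Psi(Q))$? Can it be positive and finite?

We solve both problems for all $g$ with $g(t)/\sqrt t$ nondecreasing. The standard proof of (1.1) combines a variance bound with dyadic chaining, and both steps cost logarithms. We approximate $\Delta$ instead by a martingale, in the manner of Gordin [10], with respect to the continued fraction digits of $x$. Its large increments come from the multiples of a single convergent, and their tails decay like $z^{-2}$.

For i.i.d. sums with such tails, Einmahl and Li [4] determined the lim sup from a summability condition on the large terms and a Gaussian estimate for the truncated sums. They also constructed an oscillating normalizer that gives an exact LIL. We use this division of the sum, and their normalizer appears in Corollary 3. Bálint and Terhesiu [1] proved an LIL of this kind for the Lorentz gas. In our setting the terms are dependent, and $\psi$ has no smoothness that would make them approximately stationary.

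The results are stated in Section 2. Section 3 proves the upper bound for all admissible $\psi$, and Section 4 treats bounded $q\psi(q)$. Section 5 contains examples and comments.

**2. Statement of main results.** Let $\mathcal G$ be the class of positive functions $g$ on $(0,\infty)$ such that $g(t)/\sqrt t$ is nondecreasing. Only large $t$ matter, and in examples we verify monotonicity only there. Set

$$J(g)=\int_1^\infty\frac{dt}{g(t)^2},\qquad v(t)=\frac6{\pi^2}\,tLt,\qquad \gamma(t)=\sqrt{2v(t)LLt}.$$

Note that $J(g)<\infty$ if and only if $\sum_j2^j/g(2^j)^2<\infty$.

THEOREM 1. *There is an absolute constant $C$ such that, for every admissible $\psi$ and every $g\in\mathcal G$ with $J(g)<\infty$,*

$$|\Delta(Q)|\le C\gamma(\Psi(Q))+o\big(g(\Psi(Q))\big)\qquad a.e.\tag{2.1}$$

The next result shows that neither term in (2.1) can be improved.

THEOREM 2. *Let $\psi$ be admissible with $q\psi(q)$ bounded. Let $g\in\mathcal G$ and $\alpha=\limsup_{t\to\infty}\gamma(t)/g(t)\in[0,\infty]$.*

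(a) *If $J(g)=\infty$, then $\limsup|\Delta(Q)|/g(\Psi(Q))=\infty$ a.e.*

(b) *If $J(g)<\infty$, then the set of limit points of $\Delta(Q)/g(\Psi(Q))$ is $[-\alpha,\alpha]$ a.e.*

Together, the two theorems answer Problem 1.

COROLLARY 1. *Let $g\in\mathcal G$. Then $\Delta(Q)=O(g(\Psi(Q)))$ a.e. for every admissible $\psi$ if and only if*

$$J(g)<\infty\quad\text{and}\quad tLt\,LLt=O(g(t)^2).\tag{2.2}$$

COROLLARY 2. *For every admissible $\psi$ and every $\varepsilon>0$,*

$$\Delta(Q)=o\Big(\sqrt{\Psi\,L\Psi\,LL\Psi\,(LLL\Psi)^{1+\varepsilon}}\Big)\qquad a.e.,$$

*where $\Psi=\Psi(Q)$. If $q\psi(q)$ is bounded, then for $\varepsilon=0$ even the corresponding $O$-estimate fails a.e.*

COROLLARY 3. *If $\psi$ is admissible and $q\psi(q)$ is bounded, then*

$$\limsup_{Q\to\infty}\frac{\pm\Delta(Q)}{\sqrt{\Psi\,L\Psi\,LL\Psi\,\big(1+LL\Psi\,\sin^2(LLL\Psi)\big)}}=\frac{2\sqrt3}{\pi}\qquad a.e.$$

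Theorem 2(b) will follow from a strong approximation.

THEOREM 3. *Let $\psi$ be admissible with $q\psi(q)$ bounded. On a suitable probability space there are a uniform random variable $x\in(0,1)$ and a standard Brownian motion $W$ such that, for each $g\in\mathcal G$ with $J(g)<\infty$,*

$$\Delta(Q)=W\big(v(\Psi(Q))\big)+o\big(\gamma(\Psi(Q))+g(\Psi(Q))\big)\qquad a.s.$$

**3. Proof of Theorem 1.** In this section all implied constants are absolute, and the divergence of $\sum\psi(q)$ is used only in the last paragraph. We let $x$ be uniform on $(0,1)$, with convergents $p_n/q_n$, $n\ge0$. Put $\eta_n=|q_nx-p_n|$, and let $\mathcal F_n$ be generated by the first $n$ partial quotients.

We use the following standard facts [15]. The atoms of $\mathcal F_n$ are intervals of length between $q_n^{-2}/2$ and $q_n^{-2}$, and

$$q_{n+2}\ge2q_n,\qquad q_{n+1}<1/\eta_n<q_{n+1}+q_n,\qquad \mathbb P(q_{n+1}>z\mid\mathcal F_n)\le4q_n/z,\tag{3.1}$$

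$$|qx-p|>1/(2q_n)\qquad\text{if }|q|<q_n,\ (q,p)\ne(0,0).\tag{3.2}$$

Consider the unimodular lattices $\Lambda_s=\{(q/s,\,s(qx-p)):q,p\in\mathbb Z\}$. Applying (3.2) with $n$ and $n+1$, we find that for $q_n\le s\le q_{n+1}$,

$$|w|\ge\tfrac12\max(q_n/s,\ s/q_{n+1}),\qquad 0\ne w\in\Lambda_s.\tag{3.3}$$

Suppose a unimodular lattice $\Lambda$ has no nonzero vector shorter than $\lambda$, and $\Omega$ is bounded by a closed curve of length $\ell$. Then

$$\big|\#(\Lambda\cap\Omega)-|\Omega|\big|\ll1+\ell/\lambda.\tag{3.4}$$

Indeed, an arc of length $\lambda$ meets $O(1)$ of the fundamental parallelograms of a reduced basis.

*Part* 1 (*a single block*). The letter $T$ always denotes one of $1,2,4,\dots$. Put

$$B_T=\{T,\dots,2T-1\},\qquad\psi_T=\psi(T),\qquad f_T=T\psi_T,\qquad r_T=\sqrt{T/\psi_T}.$$

Then $T=r_T\sqrt{f_T}$ and $\psi_T=\sqrt{f_T}/r_T$. By monotonicity,

$$r_{2T}\ge\sqrt2\,r_T,\qquad\sum_{T\le Q}f_T\le\Psi(Q).\tag{3.5}$$

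For $Q\in B_T$ let $D_{T,Q}=\Delta(Q)-\Delta(T-1)$, and let $D_T=D_{T,2T-1}$. These variables have mean zero. For any $s>0$ we have $D_{T,Q}=\#(\Lambda_s\cap\Omega)-|\Omega|$, where

$$\Omega=\bigcup_{q=T}^Q\Big[\frac{q-1/2}s,\frac{q+1/2}s\Big)\times\big(-s\psi(q),s\psi(q)\big).\tag{3.6}$$

Since $\psi$ is monotone, $\Omega$ has perimeter $O(T/s+s\psi_T)$.

Define the stopping times $\tau(z)=\min\{n:q_n>z\}$ and $\tau_T=\tau(r_T)\ge1$, and set

$$K_{n,T}=\min(T/q_n,\ \psi_Tq_{n+1}),\qquad m_{n,T}=\#\{k:kq_n\in B_T,\ k<q_{n+1}\psi(kq_n)\}.$$

Write $K_T=K_{\tau_T-1,T}$. Then $K_T\ge\sqrt{f_T}$, and (3.3) becomes

$$|w|\ge\sqrt{f_T}/(2K_T),\qquad0\ne w\in\Lambda_{r_T}.\tag{3.7}$$

LEMMA 1. (a) *$|D_{T,Q}|\ll K_T$ for $Q\in B_T$. If $K_T\le1/2$, then $|D_{T,Q}|\le2f_T\le\sqrt{f_T}$.*

(b) *If $K_T>3f_T$, then $D_T=m_{\tau_T-1,T}+O(1+f_T)$.*

(c) *$|\mathbb E[D_T\mid\mathcal F_n]|\ll q_n\psi_T$ for every $n$.*

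PROOF. We abbreviate $f_T,r_T,K_T$ to $f,r,K$. In (a) and (b), let $n=\tau_T-1$.

(a) By (3.4) and (3.7), $|D_{T,Q}|\ll1+K$. Suppose $K\le1/2$. Then $\sqrt f\le1/2$, so $2T\le r<q_{n+1}$ and $\psi_T\le1/(2r)\le1/(2q_n)$. Moreover, either $2T\le q_n$ or $\psi_T\le1/(2q_{n+1})$. In both cases (3.2) shows that no $q\in B_T$ satisfies $\|qx\|<\psi(q)$. Hence $|D_{T,Q}|\le2f\le\sqrt f\le K$.

(b) If $q\in B_T$ and $|qx-p|<\psi(q)$, then

$$|qp_n-pq_n|\le q_n\psi_T+2T/q_{n+1}\le3f/K<1.$$

So $(q,p)$ is a multiple of $(q_n,p_n)$. The solutions therefore correspond to the $k$ with $kq_n\in B_T$ and $k/\psi(kq_n)<1/\eta_n$. By (3.1), their number exceeds $m_{n,T}$ by at most the number of these $k$ with $k/\psi(kq_n)\in[q_{n+1},q_{n+1}+q_n)$. By monotonicity, any two such $k$ have ratio at most $1+q_n/q_{n+1}$. There are thus at most $1+2T/q_{n+1}\le1+2\sqrt f$ of them.

(c) Put $s=q_n$. By (3.3), the nonzero vectors of $\Lambda_s$ have length at least $1/2$. Suppose first that $s\ge2T$. If $s\psi_T\le1/2$, there are no solutions in $B_T$, and $|D_T|\le2f\le s\psi_T$. Otherwise (3.4) gives $|D_T|\ll1+s\psi_T\ll s\psi_T$.

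Now let $s<2T$. The average of $D_T$ over an atom $I$ of $\mathcal F_n$ equals

$$\int_{-\psi_T}^{\psi_T}\ \sum_{q\in B_T:\ \psi(q)>|u|}\frac{\#\{p:p+u\in qI\}-q|I|}{q|I|}\,du.$$

The sum of the numerators over any interval of $q$ in $B_T$ is the lattice point discrepancy of a trapezoid. For $x\in I$, the map $(q,p)\mapsto(q/s,s(qx-p))$ takes this trapezoid to one of perimeter $O(T/s)$. Its discrepancy is therefore $O(T/s)$ by (3.4). Partial summation bounds the integrand by $O(1/(s|I|))=O(s)$. □

*Part* 2 (*fluctuations beyond time $\tau_T$*). Put $A_T=\mathbb E[D_T\mid\mathcal F_{\tau_T}]$ and

$$e_{T,i}=\big\|D_T-\mathbb E[D_T\mid\mathcal F_{\tau(2^ir_T)}]\big\|_2,\qquad i\ge0.$$

The next estimate is uniform in $f_T$. Its proof uses the mean-square Fourier method for lattice points, which goes back to Kendall [14].

LEMMA 2. *We have $e_{T,i}^2\ll4^{-i/7}f_T$.*

PROOF. Again write $f,r,K$. The oscillation of $D_T$ on an interval is at most the number of *breakpoints* $(p\pm\psi(q))/q$, $q\in B_T$, in that interval, counted with multiplicity. There are $O(T^2)$ breakpoints in $[0,1]$. By Lemma 1(a) and (b), the oscillation on an atom of $\mathcal F_{\tau_T}$ is also $O(1+f)$. The atoms of $\mathcal F_{\tau(2^ir)}$ refine these atoms and have length at most $4^{-i}r^{-2}$. Hence

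$$e_{T,i}^2\ll(1+f)\,4^{-i}r^{-2}T^2=(1+f)f\,4^{-i}.\tag{3.8}$$

This settles the case $f\le2$. For $f>2$ we shall prove

$$e_{T,0}^2\ll f^{5/6}.\tag{3.9}$$

As $e_{T,i}\le e_{T,0}$, the geometric mean of (3.8) and (3.9) with weights $1/7$ and $6/7$ then gives the lemma. Put $y=f^{4/5}$ and $h=\sqrt f/y=f^{-3/10}$. Since $K$ is $\mathcal F_{\tau_T}$-measurable,

$$e_{T,0}^2\le\mathbb E[(D_T-A_T)^2;K>y]+\mathbb E[D_T^2;K\le y].$$

*The first term.* Each atom in $\{K>y\}$ has length at most $\psi_T^2/y^2$. It lies in an interval $|dx-a|<\psi_T/y$, where $a/d\in[0,1]$ is reduced and $d<T/y$. A breakpoint $(p\pm\psi(q))/q$ in this interval satisfies

$$|qa-pd|\le d\psi_T+2T\psi_T/y\le3f/y.$$

Each value of $qa-pd$ determines $q$ modulo $d$, so the interval contains $O(fT/(yd))$ breakpoints. Summing over $a$ and $d$ gives $O(fT^2/y^2)$ breakpoints. The first term is therefore

$$\ll f\cdot\frac{\psi_T^2}{y^2}\cdot\frac{fT^2}{y^2}=f^{4/5}.$$

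*The second term.* Let $\Omega$ be the set (3.6) for the whole block, with $s=r$. Let $\Omega^+$ be its $h$-neighborhood, and let $\Omega^-$ consist of the points at distance more than $h$ from its complement. For $u\ll1/h$, the $u$-neighborhood of $\partial\Omega$ has area $O(u\sqrt f)$.

Convolve $1_{\Omega^\pm}$ with a smooth probability density, obtained by scaling a fixed one so that it is supported in the disc of radius $h$. This gives a majorant and a minorant of $1_\Omega$. If $F_\pm$ is the Fourier transform of $1_{\Omega^\pm}$, Poisson summation yields

$$|D_T|\ll h\sqrt f+\sum_\pm\sum_{0\ne w\in\Lambda^*}\frac{|F_\pm(w)|}{(1+h|w|)^5}.\tag{3.10}$$

Here the dual lattice $\Lambda^*=\{(r(qx-p),-q/r)\}$ is a rotation of $\Lambda_r$. Since $r\ge\sqrt f$, the terms with $q=0$ contribute $O(f(hr)^{-5})=O(1)$. Let $\sum'$ denote summation over $w\in\Lambda^*$ with $q\ne0$.

Let $G$ be bounded and compactly supported in a horizontal strip of height $O(r)$. Plancherel's identity in the first variable and Bessel's inequality in the second give

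$$\mathbb E\sum\nolimits'|\widehat G(w)|^2=\frac1r\sum_{q\ne0}\int_{\mathbb R}|\widehat G(\xi,-q/r)|^2\,d\xi\ll\|G\|_2^2.$$

For $\rho\ge h/2$, apply this to $G=1_{\Omega^\pm}(\cdot+z)-1_{\Omega^\pm}$, with $z=(1/(4\rho),0)$ and with $z=(0,1/(4\rho))$. These functions vanish outside the $(h+|z|)$-neighborhood of $\partial\Omega$. If $\rho\le|w|<2\rho$, one of the two choices has $|e^{2\pi iz\cdot w}-1|\ge1$. Consequently

$$\mathbb E\sum\nolimits'_{\rho\le|w|<2\rho}|F_\pm(w)|^2\ll(h+1/\rho)\sqrt f.$$

On $\{K\le y\}$, (3.7) shows that $\Lambda^*$ has no nonzero vector shorter than $h/2$. By (3.4), the annulus then contains $O(\rho^2+\rho/h)$ lattice points. By Cauchy–Schwarz, its contribution to (3.10), restricted to $\{K\le y\}$, has $L^2$ norm

$$\ll(\sqrt f/h)^{1/2}(1+h\rho)^{-4}.$$

Summing over $\rho=2^{j-1}h$, $j\ge0$, we obtain

$$\mathbb E[D_T^2;K\le y]\ll h^2f+(\sqrt f/h)\log^2f\ll f^{5/6}.$$

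This proves (3.9). □

LEMMA 3. *We have $\mathbb E\max_{T\le Q}\big|\sum_{T'\le T}(D_{T'}-A_{T'})\big|^2\ll\Psi(Q)$.*

PROOF. By Lemma 2, $D_T-A_T=\sum_{i\ge0}\xi_{T,i}$ in $L^2$, where

$$\xi_{T,i}=\mathbb E[D_T\mid\mathcal F_{\tau(2^{i+1}r_T)}]-\mathbb E[D_T\mid\mathcal F_{\tau(2^ir_T)}],\qquad\|\xi_{T,i}\|_2\le e_{T,i}.$$

Fix $i$. Since $r_{4T}\ge2r_T$, the $\xi_{T,i}$ are martingale differences along $T=1,4,16,\dots$, and also along $T=2,8,32,\dots$. Doob's inequality and (3.5) bound the $L^2$ norm of their maximal partial sum by $O(4^{-i/14}\Psi(Q)^{1/2})$. Now sum over $i$. □

*Part* 3 (*the martingale*). Fix $Q$ and $t\ge\max(1,\Psi(Q))$. In this part, sums over $T$ are restricted to $T\le Q$. Put

$$Y_{n,T}=1\{q_n\le r_T\}\,\mathbb E[D_T\mid\mathcal F_{n+1}],\qquad U_n=\sum_TY_{n,T}.$$

Since $\{q_n\le r_T\}=\{\tau_T>n\}$, we have

$$M_n:=\sum_{i<n}\big(U_i-\mathbb E[U_i\mid\mathcal F_i]\big)=\sum_T\mathbb E[D_T\mid\mathcal F_{n\wedge\tau_T}].$$

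Suppose $q_n\le r_T$. If $q_{n+1}\le r_T$, then $K_{n,T}=\psi_Tq_{n+1}\le\sqrt{f_T}$ and Lemma 1(c) applies to $Y_{n,T}$. Otherwise $n=\tau_T-1$ and Lemma 1(a) applies. In either case,

$$|Y_{n,T}|\ll K_{n,T},\qquad\text{and}\qquad|Y_{n,T}|\ll\min(\psi_Tq_{n+1},\sqrt{f_T})\ \text{ if }K_{n,T}\le1/2.\tag{3.11}$$

Define

$$Z_n=\sum_{T:\,r_T\ge q_n}K_{n,T},\qquad Z_n'=\sum_{T:\,r_T\ge q_n}\min(\psi_Tq_{n+1},\sqrt{f_T}).$$

Then (3.11) gives

$$|U_n|\ll Z_n,\qquad|U_n|\ll Z_n'+Z_n1\{Z_n>1/2\}.\tag{3.12}$$

LEMMA 4. *For every irrational $x$ and every $z>0$,*

$$\sum_n\mathbb P(Z_n>z\mid\mathcal F_n)\ll t/z^2,\qquad\sum_n\mathbb E[(Z_n')^2\mid\mathcal F_n]\ll t.$$

PROOF. The blocks with $T\le zq_n/4$ contribute at most $z/2$ to $Z_n$. Thus $Z_n>z$ forces $q_{n+1}\sum_{T>zq_n/4}\psi_T>z/2$. By (3.1) and (3.5),

$$\sum_n\mathbb P(Z_n>z\mid\mathcal F_n)\ll\frac1z\sum_T\psi_T\sum_{n:\,q_n<4T/z}q_n\ll\frac t{z^2}.$$

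Next, (3.1) shows that the $T$th summand of $Z_n'$ has conditional second moment $O(f_Tq_n/r_T)$. By the inequalities of Minkowski and Cauchy–Schwarz, and the geometric growth of $r_T$,

$$\mathbb E[(Z_n')^2\mid\mathcal F_n]\ll\Big(\sum_{T:\,r_T\ge q_n}\sqrt{f_Tq_n/r_T}\Big)^2\ll\sum_{T:\,r_T\ge q_n}f_T\sqrt{q_n/r_T}.$$

Summation over $n$ gives $O(\sum_Tf_T)$. □

We shall twice use the following observation, a form of the trimming argument of Diamond and Vaaler [3]. Suppose $E_n\in\mathcal F_{n+1}$ and $\sum_n\mathbb P(E_n\mid\mathcal F_n)\le\beta$ everywhere. Conditioning on the first occurrence gives

$$\mathbb P(\text{at least two of the }E_n\text{ occur})\le\beta^2.\tag{3.13}$$

LEMMA 5. *There is an absolute constant $C_0$ such that, for all $z>0$,*

$$\mathbb P\Big(\max_{T\le Q}\max_{Q'\in B_T}|\Delta(Q')-M_{\tau_T}|>z\Big)\ll t/z^2,\tag{3.14}$$

$$\mathbb P\Big(\max_n|M_n|>C_0\gamma(t)+z\Big)\ll t/z^2+(Lt)^{-4/3}.\tag{3.15}$$

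*Moreover,*

$$\mathbb E|\Delta(Q)|\ll\Psi(Q)^{2/3}.\tag{3.16}$$

PROOF. For $Q'\in B_T$ and $n=\tau_T-1$,

$$\Delta(Q')-M_{\tau_T}=\sum_{T'\le T}(D_{T'}-A_{T'})-(D_T-D_{T,Q'})-\sum_{T'>T}Y_{n,T'}.$$

The last two terms are $O(Z_n)$, by Lemma 1(a) and (3.11). Lemmas 3 and 4 now give (3.14).

Put $y=\sqrt t\,(Lt)^{1/3}$, $U_n'=U_n1\{|U_n|\le y\}$ and $U_n''=U_n-U_n'$. Using (3.12) and integrating the tail bound of Lemma 4, we obtain, everywhere,

$$\sum_n\mathbb E[(U_n')^2\mid\mathcal F_n]\ll tLt,\qquad\sum_n\mathbb E[|U_n''|\mid\mathcal F_n]\ll t/y\le\sqrt t.\tag{3.17}$$

We recall Freedman's inequality [6]. If a martingale starts at $0$, has increments bounded by $c$, and has total conditional variance at most $V$, then its maximal modulus exceeds $a$ with probability at most $2\exp(-a^2/(2V+2ac))$.

Apply this to the sums of $U_n'-\mathbb E[U_n'\mid\mathcal F_n]$. Since $y\gamma(t)\ll tLt$, these sums stay below a large constant multiple of $\gamma(t)$ outside an event of probability $O((Lt)^{-2})$.

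By (3.13), the probability that two of the $U_n''$ are nonzero is $O((t/y^2)^2)=O((Lt)^{-4/3})$. The probability that some $|U_n|$ exceeds $z$ is $O(t/z^2)$. Together with (3.17), this proves (3.15).

Finally, (3.17) and Doob's inequality give $\mathbb E\max_n|M_n|\ll\sqrt{tLt}$. The maximum in (3.14) has mean $O(\sqrt t)$. This proves (3.16) when $\Psi(Q)\ge1$. Otherwise we use $\mathbb E|\Delta(Q)|\le2\Psi(Q)$. □

To prove Theorem 1, let $Q_j$ be the largest integer with $\Psi(Q_j)\le2^j$. Apply (3.14) and (3.15) with $Q=Q_j$, $t=2^j$ and $z=\delta g(2^{j-1})$, where $\delta>0$. The resulting probabilities are summable in $j$. Hence, almost surely, for all large $j$,

$$\max_{Q\le Q_j}|\Delta(Q)|\le C_0\gamma(2^j)+2\delta g(2^{j-1}).$$

Since $\Psi(Q)>2^{j-1}$ for $Q>Q_{j-1}$, and $\delta$ is arbitrary, (2.1) follows. □

**4. Proofs of Theorems 2 and 3.** We now assume $q\psi(q)\le b$ and allow implied constants to depend on $b$. For positive integers $k,q$,

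$$\Psi(kq)-\Psi(q)\le2b\log k.\tag{4.1}$$

Also, for every nonincreasing $\psi\le1/2$,

$$0\le\frac{\Psi(Q)}{k^2}-\frac2k\sum_{q\le Q/k}\psi(kq)\le\frac1k.\tag{4.2}$$

Put $t_n=\Psi(q_n)$ and

$$\kappa_n=\#\{k\ge1:k<q_{n+1}\psi(kq_n)\},\qquad P_{n,k}=\mathbb P(\kappa_n\ge k\mid\mathcal F_n).$$

Thus $\kappa_n=\sum_Tm_{n,T}$, summed over all blocks, and $\kappa_n\ge k$ if and only if $q_{n+1}\psi(kq_n)>k$. For $t\ge1$ we have

$$P_{n,k}\le\frac{4q_n\psi(kq_n)}k\ll\frac1{k^2},\qquad\sum_{n:\,t_n\le t}P_{n,k}\ll\frac{t+\log k}{k^2}.\tag{4.3}$$

The first bound is (3.1). For the second, use $u\psi(u)\le\Psi(u)-\Psi(u/2)$ with $u=kq_n$, followed by (4.1). No integer lies in more than two of the intervals $(kq_n/2,kq_n]$.

*Part* 1 (*reduction to multiples of convergents*). Let

$$S_n=\sum_{i\le n}\big(\kappa_i-\mathbb E[\kappa_i\mid\mathcal F_i]\big),$$

and for $Q\in B_T$ put $n(Q)=\tau_T-1$.

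LEMMA 6. *If $g\in\mathcal G$ and $J(g)<\infty$, then almost surely*

$$\Delta(Q)=S_{n(Q)}+o\big(g(\Psi(Q))\big),\qquad t_{n(Q)}\sim\Psi(Q).$$

PROOF. Fix $Q$ and $t$ as in Part 3 of Section 3. We always have $Y_{n,T}-m_{n,T}=O(1)$. For $n=\tau_T-1$ this follows from Lemma 1(a), (b) and the bound $m_{n,T}\le2K_{n,T}$. For other $n$ it follows from (3.11) and $K_{n,T}\le\sqrt{f_T}\le\sqrt b$. Moreover, $m_{n,T}=0$ when $K_{n,T}\le1/2$. Thus (3.11) shows that $R_n=U_n-\sum_{T\le Q}m_{n,T}$ satisfies

$$|R_n|\ll Z_n'+\sum_{T\le Q}1\{K_{n,T}>1/2\}.$$

By (3.1), $\mathbb P(K_{n,T}>1/2\mid\mathcal F_n)\ll1\{q_n<2T\}f_Tq_n/T$. The second argument in Lemma 4, with $2T$ in place of $r_T$, therefore gives $\sum_n\mathbb E[R_n^2\mid\mathcal F_n]\ll t$.

It remains to account for the blocks $T>Q$. Let $T_0$ be the largest power of two not exceeding $Q$. By (4.3), $\mathbb E[m_{n,T}\mid\mathcal F_n]\ll q_n\psi_T\ll q_n/r_T$. Hence

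$$\mathbb E\sum_{n<\tau_{T_0}}\sum_{T>Q}m_{n,T}\ll r_{T_0}\sum_{T>T_0}1/r_T\ll1.$$

Doob's and Markov's inequalities now give

$$\mathbb P\Big(\max_{n<\tau_{T_0}}|M_{n+1}-S_n|>z\Big)\ll t/z^2+1/z.$$

Combine this with (3.14), and apply the Borel–Cantelli lemma as at the end of Section 3. This proves the first assertion.

For the second, let $Q\in B_T$ and $n=n(Q)$. Then $t_n\le\Psi(r_T)\le t_{n+1}$. Also $\Psi(r_T)=\Psi(Q)+O(1)$, because $r_T\psi_T=T/r_T\le\sqrt b$.

With $k=\kappa_n+1$ we have $q_{n+1}\psi(kq_n)\le k$. So (4.1) gives

$$t_{n+1}\le\Psi(kq_n)+2k\le t_n+O(1+\kappa_n).$$

Finally, (4.3), applied on the ranges $2^{j-1}<t_n\le2^j$, shows that $\kappa_n\le t_n^{2/3}$ eventually. Hence $t_{n+1}\sim t_n$. □

*Part* 2 (*the truncated variance*). Let $N^*_\psi(Q)$ count the coprime pairs $(q,p)$ with $1\le q\le Q$ and $|qx-p|<\psi(q)$. For every nonincreasing $\psi:\mathbb N\to(0,1/2]$ with $\Psi(Q)\ge1$,

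$$\mathbb E\big|N^*_\psi(Q)-6\pi^{-2}\Psi(Q)\big|\ll\Psi(Q)^{2/3}.\tag{4.4}$$

To see this, write $N_\psi^*(Q)=\sum_j\mu(j)N_j$ by Möbius inversion, where $N_j$ is the unrestricted count up to $Q/j$ for the function $\psi(j\,\cdot)/j$. By (3.16) and (4.2), $\mathbb E|N_j-\mathbb EN_j|\ll(\Psi(Q)/j^2)^{2/3}$. Also, $\mathbb EN_j$ differs from $\Psi(Q)/j^2$ by at most $\min(1/j,\Psi(Q)/j^2)$. Summation over $j$ gives (4.4).

Now put

$$y_n=\lceil\sqrt{t_n}\,(Lt_n)^{1/3}\rceil,\qquad X_n=\kappa_n\wedge y_n-\mathbb E[\kappa_n\wedge y_n\mid\mathcal F_n].$$

LEMMA 7. *Almost surely, $V(t):=\sum_{n:\,t_n\le t}\mathbb E[X_n^2\mid\mathcal F_n]\sim v(t)$.*

PROOF. Let $t$ be large, and let $Q$ be the largest integer with $\Psi(Q)\le t$. Put $k_1=(Lt)^2$ and $k_2=\sqrt t/(Lt)^3$. We have

$$\mathbb E[(\kappa_n\wedge y_n)^2\mid\mathcal F_n]=\sum_{k\le y_n}(2k-1)P_{n,k}.$$

By (4.3), the squared conditional means contribute $O(t)$ to $V(t)$, and the terms with $k<k_1$ or $k>k_2$ contribute $O(tLLt)$. Indices with $y_n<k_2$ satisfy $t_n\le k_2^2$, so extending their sums up to $k_2$ costs $O(t)$. Hence

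$$V(t)=\sum_{k_1\le k\le k_2}(2k-1)\sum_{q_n\le Q}P_{n,k}+O(tLLt).\tag{4.5}$$

Fix $k\in[k_1,k_2]$, and set $\phi(q)=\psi(kq)/k$ and $\theta=(1+b/k^2)^{-1}$. Then $q\phi(q)\le b/k^2<1/2$. By Legendre's criterion, all reduced solutions of $|qx-p|<\phi(q)$ are convergents. By (3.1),

$$\eta_n<\theta\phi(q_n)\ \Longrightarrow\ \kappa_n\ge k\ \Longrightarrow\ \eta_n<\phi(q_n).$$

Therefore

$$N^*_{\theta\phi}(Q)\le\sum_{q_n\le Q}1\{\kappa_n\ge k\}\le N^*_\phi(Q).$$

By (4.1) and (4.2), $2\sum_{q\le Q}\phi(q)=t/k^2+O(1/k)$. By (4.3), the martingale sum $\sum_{q_n\le Q}(1\{\kappa_n\ge k\}-P_{n,k})$ has second moment $O(t/k^2)$. Thus (4.4) yields

$$\mathbb E\Big|\sum_{q_n\le Q}P_{n,k}-\frac{6t}{\pi^2k^2}\Big|\ll\Big(\frac t{k^2}\Big)^{2/3}+\frac t{k^4}.$$

Multiplied by $2k-1$ and summed over $[k_1,k_2]$, these errors total $O(t/(Lt)^2)$. The main terms total $v(t)+O(tLLt)$. By (4.5) and Markov's inequality, $V(t)=v(t)+O(tLLt)$ outside an event of probability $O((Lt)^{-2})$. These probabilities are summable along $t=(1+\delta)^j$ for every $\delta>0$. Since $V$ is monotone, the lemma follows. □

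*Part* 3 (*proof of Theorem* 3). We first remove the truncation. Consider the indices with $2^{j-1}<t_n\le2^j$. By (4.3) and (3.13), the probability that two of them have $\kappa_n>y_n$ is $O(j^{-4/3})$. The probability that one of them has $\kappa_n>\delta g(2^{j-2})$ is summable in $j$, again by (4.3). The sum of $\mathbb E[(\kappa_n-y_n)^+\mid\mathcal F_n]$ over these indices is $O(2^{j/2})$, which is $o(g(2^{j-2}))$.

Since $g(2^j)$ grows at least geometrically, summing over $j$ gives

$$S_n=\sum_{i\le n}X_i+o\big(g(t_n/2)\big)\qquad\text{a.s.}\tag{4.6}$$

We next use the Skorokhod embedding for martingales ([11], Appendix I). Given the first $n$ partial quotients, embed the conditional law of $X_n$ in the next segment of a Brownian motion $W$. Then use an independent randomization to draw the next partial quotient from its conditional law given $X_n$ and the earlier quotients. This constructs a uniform $x$ and times $\theta_n\ge0$ such that

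$$\sum_{i\le n}X_i=W(\theta_0+\dots+\theta_n).$$

Given the past, $\theta_n$ has mean $\mathbb E[X_n^2\mid\mathcal F_n]$ and second moment $O(\mathbb E[X_n^4\mid\mathcal F_n])$. By (4.3),

$$\sum_{2^{j-1}<t_n\le2^j}\frac{\mathbb E[X_n^4\mid\mathcal F_n]}{v(t_n)^2}\ll\frac{4^jj^{2/3}}{4^jj^2}=j^{-4/3}.$$

The martingale convergence theorem, Kronecker's lemma and Lemma 7 imply that $\theta_0+\dots+\theta_n\sim v(t_n)$ almost surely.

Finally, Brownian paths almost surely satisfy

$$W(s')-W(s)=o\big(\sqrt{sLLs}\big)\qquad\text{whenever }s\to\infty,\ s'/s\to1;\tag{4.7}$$

see Theorem 1.2.1 of [2]. Lemma 6, (4.6) and (4.7) now give Theorem 3. □

*Part* 4 (*proof of Theorem* 2). (a) Fix $\lambda>0$, and put

$$k(q)=\lceil\lambda g(2\Psi(q))\rceil,\qquad\phi(q)=\psi(k(q)q)/k(q).$$

The function $\phi$ is nonincreasing. For $Q_j<q\le Q_{j+1}$ we have $k(q)\le\ell_j:=\lceil\lambda g(2^{j+2})\rceil$. By (4.1) and (4.2),

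$$2\sum_{Q_j<q\le Q_{j+1}}\phi(q)\ge\frac{2^j-O(\ell_j)}{\ell_j^2}.$$

The series $\sum2^j/\ell_j^2$ diverges, and it still diverges after we delete the terms with $\ell_j>2^{2j/3}$. Hence $\sum\phi(q)=\infty$. By Khintchine's theorem, almost every $x$ has infinitely many solutions of $\|qx\|<\phi(q)$. Only finitely many of them have $k(q)>\Psi(q)^2$, by the Borel–Cantelli lemma and the convergence of $\sum\psi(q)/\Psi(q)^2$.

Take a large solution $q$ with $k=k(q)\le\Psi(q)^2$. Each of $q,2q,\dots,kq$ is counted by $N$. By (4.1), $\Psi(kq)\le2\Psi(q)$ and $\Delta(kq)-\Delta(q-1)\ge k/2$. Therefore $|\Delta(Q)|\ge\lambda g(\Psi(Q))/4$ for $Q=q-1$ or for $Q=kq$. As $\lambda$ is arbitrary, (a) follows.

(b) Theorem 3 and the LIL for $W$ give $\limsup|\Delta|/g(\Psi)\le\alpha$. This finishes the proof if $\alpha=0$, so assume $\alpha>0$.

Choose $u_i\to\infty$ with $\gamma(u_i)/g(u_i)\to\alpha$, and fix a small $\delta>0$. Because $g(t)/\sqrt t$ is nondecreasing, for large $i$ we have

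$$\frac{\gamma(s)}{g(s)}\ge(1-\delta)\frac{\gamma(u_i)}{g(u_i)},\qquad u_i^{1-\delta}\le s\le u_i.\tag{4.8}$$

Put $s_l=\delta^{-2l}$. The events

$$E_l=\{W(v(s_l))-W(v(s_{l-1}))\ge(1-\delta)\gamma(s_l)\}$$

are independent, and $\mathbb P(E_l)\ge(Ls_l)^{\delta-1}$ for large $l$. The number of $s_l$ in $[u_i^{1-\delta},u_i]$ has order $Lu_i$. Thus the probability that none of the corresponding events occurs tends to zero. Almost surely, infinitely many of these intervals contain an $s_l$ for which $E_l$ occurs.

Eventually $|W(v(s_{l-1}))|\le2\delta\gamma(s_l)$, so $W(v(s_l))\ge(1-3\delta)\gamma(s_l)$ at these points. Take the largest $Q$ with $\Psi(Q)\le s_l$. Theorem 3, (4.7) and (4.8), followed by $\delta\to0$, give $\limsup\Delta/g(\Psi)\ge\alpha$. The same argument applies to $-\Delta$.

In particular, $\Delta$ changes sign infinitely often. Its increments are bounded by $1$, and $g(\Psi(Q))$ increases to infinity. Hence $|\Delta|/g(\Psi)$ can increase by only $o(1)$ in one step, and every point of $[-\alpha,\alpha]$ is a limit point. □

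**5. Examples and comments.** Corollary 1 follows from Theorem 1 and from Theorem 2 with $\psi(q)=1/(2q)$. For Corollary 2, take $g(t)^2=tLt\,LLt\,(LLLt)^{1+\varepsilon}$. Then $\gamma=o(g)$, and $J(g)<\infty$ exactly when $\varepsilon>0$.

More generally, suppose that $h(t)=g(t)^2/(tLt)$ is nondecreasing. Then $J(g)<\infty$ forces $LLt=o(h(t))$. So the lim sup in Theorem 2 is $0$ or $\infty$, according as $J(g)$ is finite or infinite. A normalizer giving an exact LIL therefore cannot have this form.

EXAMPLE. Consider the normalizer from Section 5 of [4], up to a constant factor:

$$g(t)^2=tLt\,LLt\,\big(1+LLt\,\sin^2(LLLt)\big).$$

In the variable $s=LLt$, the derivative of $\log(g(t)^2/t)$ is at least $1-s^{-1/2}$. Thus $g\in\mathcal G$. The substitution $y=LLLt$ turns the tail of $J(g)$ into

$$\int^\infty\frac{dy}{1+e^y\sin^2y}.$$

This converges, because the interval of length $\pi$ centered at $k\pi$ contributes $O(e^{-k\pi/2})$. Finally, $\limsup\gamma/g=2\sqrt3/\pi$, attained along the zeros of the sine. Theorem 2(b) now gives Corollary 3.

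Some growth restriction on $q\psi(q)$ is necessary in Theorem 2. For constant $\psi$, the quantity $|\Delta(Q)|$ is bounded by the unnormalized discrepancy of $(qx)_{q\le Q}$, which is $O((\log Q)^{1+\varepsilon})$ a.e. Theorem 1 thus describes the worst case over all admissible $\psi$, and Theorem 2 shows that every $\psi$ with $q\psi(q)$ bounded is a worst case up to a constant factor. We have not determined whether $C=1$ is permissible in (2.1) when $q\psi(q)$ is unbounded, and we have not treated inhomogeneous approximation.
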